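\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sH}{\mathsf H}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sa}{\mathsf a}
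\newcommand{\sbb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Singularity formation for smooth and for scale-invariant Euler flows with octahedral symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth finite-energy solutions of the 3D incompressible Euler equations which have the full octahedral symmetry and become singular in finite time. The initial vorticity is compactly supported in the interior of the fundamental domain $\{0<x_3<x_2<x_1\}$, and the result holds for every finite symmetry group of $\R^3$ or $\T^3$. We also prove blow-up from $C^\infty$ data for the system on $\Sp^2$ which governs scale-invariant solutions. This answers a question of Elgindi and Jeong, and it covers every finite group for which that system is determined.
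\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the 3D incompressible Euler equations
\begin{equation}\label{eq:Euler}
\partial_t u+u\cdot\nabla u=-\nabla p,\qquad \nabla\cdot u=0,
\end{equation}
in the presence of a finite group of symmetries. The vorticity $\omega=\nabla\times u$ satisfies $\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u$.

\subsection{Octahedral symmetry}

Let $G$ be a finite group of isometries of $\R^3$ or $\T^3$. We call a vector field \emph{symmetric} if $u(gx)=gu(x)$ for all $g\in G$, where $g$ acts on vectors through its linear part. The main examples are the group $\cO$ of the 24 rotations of the cube and the group $\tilde\cO$ of all 48 signed permutation matrices. The mirror planes of $\tilde\cO$ cut $\R^3$ into copies of
\[
\tilde U=\{x_1>x_2>x_3>0\},
\]
and a symmetric velocity is tangent to each of them. Highly symmetric flows of this kind go back to Kida \cite{Kida}, and were proposed as candidates for blow-up in \cite{BP,Pelz}.

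Elgindi and Jeong \cite[Theorem B]{EJ} proved finite-time blow-up in $\tilde U$. Their vorticity is nonzero at the vertex, where it obeys a closed system of ODEs. Its extension to $\R^3$ is therefore discontinuous, and the extended velocity is only Lipschitz. This mechanism is not available for continuous symmetric vorticities, since these vanish at the origin.

The same paper considers \emph{scale-invariant} solutions, for which $u(t,\lambda x)=\lambda u(t,x)$ for all $\lambda>0$. The vorticity then has the form $h(t,x/|x|)$, and \eqref{eq:Euler} reduces to a closed system on the unit sphere:
\begin{equation}\label{eq:SI}
\partial_t h+u\cdot\nabla h=h\cdot\nabla u,\qquad u=\nabla\times(-\Delta)^{-1}h.
\end{equation}
This system is locally well-posed for $\cO$-symmetric $h\in C^\alpha(\Sp^2)$, $0<\alpha<1$ \cite[Theorem 1.3]{EJ}. Whether such a solution can blow up is posed as an open problem after \cite[Theorem 1.5]{EJ}.

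\subsection{Main results}

Our first result removes the discontinuities from the theorem of Elgindi and Jeong.

\begin{mainthm}[Singularity formation for smooth solutions]\label{thm:A}
Let $G$ be any finite group of isometries of $\R^3$ or $\T^3$. There is a symmetric divergence-free $u_0\in\bigcap_nH^n$ whose smooth solution of \eqref{eq:Euler} has a finite lifespan $T^*$, with
\[
\int_0^{T^*}\nrm{\omega(t)}_{L^\infty}\,dt=\infty .
\]
The initial vorticity is compactly supported in the set of points with trivial stabilizer. In particular, for $G=\tilde\cO$ acting on $\R^3$, its restriction to $\tilde U$ belongs to $C_c^\infty(\tilde U)$.
\end{mainthm}

The second result settles the problem on the sphere, in the smooth category.

\begin{mainthm}[Singularity formation for scale-invariant solutions]\label{thm:B}
Let $G\subset O(3)$ be a finite group acting irreducibly on $\R^3$, for instance $\cO$ or $\tilde\cO$. There is a symmetric divergence-free $u_0\in C^\infty(\R^3\setminus\{0\})$, homogeneous of degree one, whose smooth scale-invariant solution has a finite lifespan $T^*$, with
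\[
\int_0^{T^*}\nrm{h(t)}_{L^\infty(\Sp^2)}\,dt=\infty .
\]
\end{mainthm}

\begin{remark}
Some comments on these statements are in order.
\begin{itemize}
\item For $G\supset\cO$, the velocity in Theorem \ref{thm:B} is the one given by the Biot--Savart law, by \cite[Proposition 2.5]{EJ}. Thus \eqref{eq:SI} blows up in $C^\alpha(\Sp^2)$ for every $0<\alpha<1$, from a single $C^\infty$ datum.
\item Irreducibility is necessary for the scale-invariant problem to be determined. If $G$ preserves a line, it commutes with a trace-free symmetric matrix $S\neq0$. Then $u=\alpha(t)Sx$ is a symmetric irrotational solution for every function $\alpha$.
\item We do not determine the rate or the location of the singularity. Unlike the blow-up in \cite{EJ}, ours is not shown to be stable. The construction takes place away from the mirror planes, so the collapse of a smooth finite-energy flow onto the origin, as envisaged in \cite{Pelz}, remains open.
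\end{itemize}
\end{remark}

\subsection{Ideas of the proof}

The two theorems are proved together. The argument is self-contained apart from classical local theory.

\medskip
\noindent(1) The general scheme.
\smallskip

\noindent We build a sequence of exact solutions. Each is obtained from the previous one by adding a localized wave, which is tiny at first and is amplified by the shear of the preceding wave. The initial data converge in $C^\infty$ while the velocity gradients diverge. Cascades of this type originate in work of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The unforced scheme is due to OpenAI \cite{OA} (see also \cite{Zheng}), and we take three further ideas from that paper.
\begin{itemize}
\item Corrections are found from a two-point problem in time, which is coercive under an upper bound on the pressure Hessian (compare \cite{Brenier}).
\item This bound is preserved by using a wave profile whose slope is almost nonnegative.
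\item A boundary term at $t=0$ localizes the change in the initial data.
\end{itemize}
Cutting off the wave in time and truncating in frequency are as in \cite{ABC}. A nonlinear correction of particle paths with prescribed final positions is used in \cite{BCH}, and hierarchies of means and oscillations go back to \cite{Cheverry}.

\medskip
\noindent(2) The two-point problem on the sphere.
\smallskip

\noindent Scale-invariant solutions have infinite energy, and the variational structure behind the coercivity is lost. Indeed, fields of degree $1$ pair naturally with fields of degree $-4$ and not with themselves. We use an explicit isomorphism between the divergence-free fields of these two degrees. It is positive because an irreducible group has no invariant spherical harmonics of degree one or two. Its commutator with the material derivative involves $u$ but not $\nabla u$.

\medskip
\noindent(3) Amplification orthogonal to a material line.
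\smallskip

\noindent Scale invariance forces every wave vector to be orthogonal to the position vector. This rules out the three-dimensional geometry of \cite{OA,ABC} and leaves a scalar amplitude equation of Boussinesq type. A wave can amplify its successor only near a critical point of its amplitude. Bang, Cheskidov and Hou \cite{BCH} use a nondegenerate critical point, following work of X.~Chen, H.~Hou and H.~Xiang on the Boussinesq system. The angle which controls the gain is then only halved at each step. In \cite{AB}, a degenerate critical point is produced by an external force.

We show that a nearly degenerate critical point reproduces itself without any force. If the old amplitude is close to a cubic, the new one solves a perturbation of
\begin{equation}\label{eq:model}
(\wp^2\Theta')'=(\mu-\wp\wp'')\Theta,\qquad \wp(\tau)=\tau^2(1-\tau).
\end{equation}
For a suitable $\mu$, the solution again has two critical points as close together as we wish. The parameter $\mu$ is proportional to the reciprocal of the local strength of the old wave. We can therefore tune it after that wave has been built, by choosing which particle to follow. The gain is exponentially large, so all other estimates may lose arbitrary powers.

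\subsubsection*{Other blow-up results for the 3D Euler equations}

Blow-up with $C^{1,\alpha}$ velocity was proved by Elgindi \cite{Elgindi} for small $\alpha$, and later for all $\alpha<1/3$ \cite{Shk,Chen,SWZZ}. Chen and Hou \cite{CH} treated smooth data in a cylinder. Smooth unforced blow-up away from boundaries is known for odd flows on $\R^3$ \cite{OA} and $\T^3$ \cite{ABC}, and for axisymmetric flows with swirl \cite{Ax,BCH}. Since the pressure is nonlocal and these solutions are not known to be stable, one cannot obtain Theorem \ref{thm:A} by superposing copies of them. We know of no earlier blow-up result for \eqref{eq:SI} with continuous $h$.

\subsubsection*{Organization of the paper}

Section \ref{sec:lag} sets up the Lagrangian formulation, and Section \ref{sec:bvp} treats the two-point problem. Section \ref{sec:ode} studies the amplitude equation. In Section \ref{sec:wave} we add one wave to a given solution, and in Section \ref{sec:blowup} we iterate.

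\subsubsection*{Notations}
\begin{itemize}
\item In the \emph{flat case} (F) we work on $\R^3$ or $\T^3$. In the \emph{scale-invariant case} (S), the group $G$ is irreducible and all fields are homogeneous on $\R^3\setminus\{0\}$, with velocities and displacements of degree one. In case (S), norms and integrals are taken over $\Sp^2$, and a ball around a unit vector stands for the cone which it generates.
\item We write $(\nabla X)_{ij}=\partial_jX_i$ and $(v\otimes m)z=(m\cdot z)v$, and $\adj$ is the adjugate matrix. A dot is a time derivative at fixed label. The relation $f\equiv f'$ means that $f-f'$ is a gradient.
\item The parameters $P$ and $k$ are large. Constants $C$, including exponents, do not depend on them or on the flow under consideration.
\end{itemize}

\section{The Lagrangian formulation}\label{sec:lag}

\subsection{Function spaces}

Let $Z_1,Z_2,Z_3$ be the partial derivatives in case (F), and the Lie derivatives along the coordinate rotations in case (S). They are skew-adjoint, obey the Leibniz rule, and commute with $\nabla$, $\dv$ and $\curl$. For a word $w$ in the letters $1,2,3$, let $Z^w$ be the corresponding product. Set
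\[
\nrm{f}_n=\max_{|w|\le n}\nrm{Z^wf}_{L^2},\qquad [f]_\rho=\sum_{n\ge0}\frac{\rho^n}{n!^2}\max_{|w|=n}\nrm{Z^wf}_3 .
\]
The first norm is equivalent to that of $H^n$, and $\nrm{\cdot}_{-1}$ will denote the $H^{-1}$ norm. For functions of time, put $\nrm{f}_{i,n}=\max_{l\le i}\operatorname{ess\,sup}_t\nrm{\partial_t^lf}_n$, and define $[f]_{i,\rho}$ by using $\nrm{\cdot}_{i,3}$ in place of $\nrm{\cdot}_3$.

We say that $f$ has \emph{size} $P$ if $\nrm{f}_n\le n!^2P^{n+1}$ for all $n$. In that case $[f]_\rho\le P^C$ for $\rho\le1/(2P)$. Conversely, $[f]_\rho\le1$ implies that $f$ has size $1/\rho$. Since $\nrm f_n^2\le\nrm f_0\nrm f_{2n}$, a function of size $P$ also satisfies
\begin{equation}\label{eq:interp}
\nrm f_n\le\nrm f_0^{1/2}\,n!^2(4P)^{n+1}.
\end{equation}
The same statements hold with time derivatives included.

In case (F), let $\cQ=\nabla\Delta^{-1}$, the mean being discarded on $\T^3$. In case (S), for $\phi$ of degree zero, let
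\[
\cQ\phi=\nabla\big(|x|^2(\Delta_{\Sp^2}+6)^{-1}\phi\big),
\]
the spherical harmonics of degree two being discarded. An irreducible group has no invariant harmonics of degree one or two, so nothing is discarded when $\phi$ is invariant. In both cases $\PP=I-\cQ\dv$ is bounded on each $H^n$ and commutes with the $Z_i$. On symmetric fields it is the projection onto divergence-free fields along gradients.

\begin{lemma}[Local theory]\label{lem:local}
In both cases, a symmetric divergence-free $u_0\in\bigcap_nH^n$ generates a unique maximal smooth symmetric solution on some interval $[0,T^*)$. If $T^*<\infty$, then $\int_0^{T^*}\nrm\omega_{L^\infty}dt=\infty$. If $T<T^*$ and smooth symmetric data $u_0^j$ tend to $u_0$ in $H^3$, then for large $j$ their solutions exist on $[0,T]$ and are bounded there in $C^1$, uniformly in $j$.
\end{lemma}

\begin{proof}
Case (F) is classical \cite{Kato,BKM}, and the same proofs apply in case (S). There $u\cdot\nabla$ acts as a first-order operator on $\Sp^2$, and $\nabla p=-\cQ\tr(\nabla u)^2$, where $\cQ$ gains one derivative. This gives the usual energy inequalities
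\[
\tfrac{d}{dt}\nrm u_{H^n}\le C_n\nrm{\nabla u}_{L^\infty}\nrm u_{H^n},\qquad
\tfrac{d}{dt}\nrm w_{H^3}\le C(\nrm u_{H^4}+\nrm w_{H^3})\nrm w_{H^3},
\]
where $w$ is the difference between $u$ and a second solution. The div--curl system is elliptic and has no symmetric kernel. Hence $u$ is obtained from $\omega$ by an operator of order $-1$ on $\Sp^2$, and $\nrm{\nabla u}_{L^\infty}\le C(1+\nrm\omega_{L^\infty})\log(e+\nrm u_{H^3})$.
\end{proof}

\subsection{Flows and residuals}

Fix a point $a_0$ with trivial stabilizer, of unit length in case (S). Fix $r_0>0$ so small that the balls $B(ga_0,3r_0)$, $g\in G$, are embedded and disjoint. In case (F), fix an invariant Gevrey-2 function $0\le\chi\le1$ which is compactly supported in these balls and equals one on the balls $B(ga_0,2r_0)$. In case (S), put $\chi=1$.

A \emph{flow} on $[0,T]$ is a map $X(t,a)$ such that $X-\id$ is symmetric, $\nrm{X-\id}_{2,n}<\infty$ for all $n$, and $\det\nabla X\ge1/2$. Each $X(t,\cdot)$ is then a one-sheeted covering, hence a diffeomorphism. We do not require $X(0)=\id$. We write
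\[
F=\nabla X,\qquad M=\dot FF^{-1}.
\]
Given also a time-independent symmetric field $W$, define the residuals
\[
\cE(X)=\PP(F^T\ddot X),\qquad \cD(X)=\cQ(\det F-1),\qquad \cI(X,W)=\PP(F^T\dot X-\chi W)\big|_{t=0},
\]
and set $\Res(X,W)=\nrm\cE_{0,0}+\nrm\cD_{2,0}+\nrm\cI_0$. The pair $(X,W)$ has size $P$ if $\nrm{X-\id}_{2,n}+\nrm W_n\le n!^2P^{n+1}$ for all $n$. It is a \emph{solution} if $\Res(X,W)=0$.

For a solution, $u=\dot X\circ X^{-1}$ is a smooth solution of \eqref{eq:Euler}, and $M=\nabla u\circ X$. Moreover,
\begin{equation}\label{eq:support}
\omega\circ X=F\curl(\chi W)\quad\text{at }t=0.
\end{equation}
If the solution has size $P$, then $\nrm u_6\le P^C$ by the chain rule. The equation bounds $\nabla p$ and $\partial_t\nabla p$ in $H^4$ by $P^C$. As $\ddot F=-(\nabla^2p\circ X)F$, we obtain
\begin{equation}\label{eq:third}
\nrm{F^{-1}}_{L^\infty}+\nrm{\partial_t^iF}_{L^\infty}\le P^C,\qquad 0\le i\le3 .
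\end{equation}

For any flow, let $K(X)$ be the least $K\ge1$ such that, at all times and labels,
\begin{equation}\label{eq:K}
z\cdot\ddot FF^{-1}z\ge-K|z|^2\ \ (z\in\R^3),\qquad
\begin{cases}
|M(0,a)|\le K\ \text{ if }\chi(a)\ne1&\text{in case (F)},\\
|\dot X|+|\ddot X|\le K|X|&\text{in case (S)}.
\end{cases}
\end{equation}
For a solution, the first inequality says that $\nabla^2p\le K$.

The next lemma expresses the familiar fact that no derivative is lost in Lagrangian coordinates \cite{EM}.

\begin{lemma}\label{lem:poly}
Each of $\cE,\cD,\cI$ is a sum of bounded multilinear maps of $(X-\id,W)$, of degree at most three. Here the arguments carry the norms $\nrm\cdot_{2,3}$ and $\nrm\cdot_3$, and the values carry the norms $\nrm\cdot_{0,3}$, $\nrm\cdot_{2,3}$ and $\nrm\cdot_3$, respectively. The same holds for the corresponding norms $[\,\cdot\,]$, uniformly for small $\rho$.
\end{lemma}

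\begin{proof}
We use that $H^2$ is an algebra, together with $\nrm w_3\le C(\nrm w_0+\nrm{\dv w}_2+\nrm{\curl w}_2)$. The identity $\curl(\nabla A^TB)=\sum_i\nabla B_i\times\nabla A_i$ gives $\nrm{\PP(\nabla A^TB)}_3\le C\nrm A_3\nrm B_3$, which handles $\cE$ and $\cI$. For $\cD$, Piola's identity gives
\begin{equation}\label{eq:piola}
\det(F+\nabla\eta)-\det F=\dv\int_0^1\adj(F+r\nabla\eta)\,\eta\,dr .
\end{equation}
With $F=I$, the left side controls the $H^2$ norm of $\dv\cD$, and the right side controls the $L^2$ norm of $\cD$. All these multilinear maps obey the Leibniz rule with respect to the $Z_i$, with $\chi$ counted as a factor. The last assertion follows because $\binom ni i!^2(n-i)!^2\le n!^2$.
\end{proof}

\section{Estimates for a two-point problem}\label{sec:bvp}

\subsection{Main statements}

Given a flow $X$, let $\kappa$ be a large fixed multiple of $\nrm{M(0)}_{L^\infty}$. For a field $\xi$, write $\eta=F\xi$ and define
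\[
\cL\xi=F^T(\ddot\eta-\ddot F\xi)=F^T(F\ddot\xi+2\dot F\dot\xi),\qquad
\cL_0\xi=\big(F^T\dot\eta-\dot F^T\eta-\kappa\chi F^T\eta\big)\big|_{t=0}.
\]

\begin{proposition}[The linear problem]\label{prop:linear}
There is $c_0>0$ with the following property. Let $X$ be a flow of size $P$ on $[0,T]$, with $T\ge1/P$ and $K(X)T\le c_0$. In case (S), assume $\det F=1$. Let $f,f_0,y$ be symmetric, with $\PP y=0$. Then there is a symmetric $\xi$, depending linearly on these data, such that
\begin{equation}\label{eq:LP}
\cL\xi\equiv f,\qquad \cL_0\xi\equiv f_0,\qquad \cQ\dv\xi=y,\qquad \PP\xi(T)=0 .
\end{equation}
For $n\ge3$ and $\rho\le P^{-C}$, it satisfies
\[
\nrm\xi_{2,n}\le P^{C_n}\big(\nrm f_{0,n}+\nrm{f_0}_n+\nrm y_{2,n}\big),\qquad
[\xi]_{2,\rho}\le P^C\big([f]_{0,\rho}+[f_0]_\rho+[y]_{2,\rho}\big).
\]
\end{proposition}

\begin{proposition}[Correcting an approximate solution]\label{prop:correct}
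There is $C_0\ge1$ such that for every $s\ge3$ one can find $N$ and $k_s$ with the following property. Let $k\ge k_s$, and let $(Y,V)$ be a pair on $[0,T]$, with $T\ge1/k$, such that
\[
\nrm{Y-\id}_{2,n}+\nrm V_n\le k^{n+1}\ \ (n\le2N),\qquad \Res(Y,V)\le k^{-N},\qquad (K(Y)+1)T\le c_0 .
\]
Then there is a solution $(X,W)$ of size $k^{C_0}$ with $\nrm{X-Y}_{2,s}\le1/k$ and $K(X)\le K(Y)+1/k$.
\end{proposition}

It is important that $C_0$ does not depend on $s$. This prevents the loss of derivatives from accumulating along the iteration.

\subsection{Test fields in the scale-invariant case}

Write $\ip w\zeta=\int w\cdot\zeta$. A \emph{test field} is a divergence-free field, of degree $-4$ in case (S). Test fields are orthogonal to gradients. In case (S) this holds because
\begin{equation}\label{eq:sphere}
\int_{\Sp^2}\dv w=0\ \text{ if $w$ has degree $-2$},\qquad
\int_{\Sp^2}\phi\circ X=\int_{\Sp^2}\phi\ \text{ if $\phi$ has degree $-3$},
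\end{equation}
for any volume-preserving diffeomorphism $X$ of degree one. The first identity is the divergence theorem in a shell. For the second, note that $\int_{\Sp^2}\phi=\int_{1<\varrho<e}\phi\,dx$ for every positive function $\varrho$ of degree one.

For a field $w$ of degree one, let $w_r=w\cdot x/|x|^2$ and
\[
\cK w=5|x|^{-3}\nabla\Delta_{\Sp^2}^{-1}w_r,\qquad Jw=|x|^{-5}w+\cK w .
\]
Here $\Delta_{\Sp^2}^{-1}$ annihilates constants, and its values are extended with degree zero. Let $\Pi$ be the projection onto the spherical harmonics of degrees one and two.

\begin{lemma}\label{lem:J}
The map $J$ is an $L^2$ isomorphism from the divergence-free fields of degree one onto the test fields. For every $w$ of degree one,
\begin{equation}\label{eq:Jpos}
\ip w{Jw}\ge\tfrac14\nrm w_0^2-C\nrm{\Pi w_r}_0^2 .
\end{equation}
If $u,\alpha,w$ have degree one, $\dv u=\dv w=0$, and $|u|,|\alpha|\le K|x|$, then
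\begin{equation}\label{eq:Jcomm}
\nrm{[u\cdot\nabla,J]w}_0\le CK\nrm w_0,\qquad |\ip{w\cdot\nabla\alpha}{\cK w}|\le CK\nrm w_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\cK$ sees only the radial component and produces a tangential field. Hence $J$ is invertible on all fields, with $J^{-1}\varphi=|x|^5(\varphi-\cK(|x|^5\varphi))$. Let $\mu$ be the mean of $w_r$. Then $\dv Jw=|x|^{-5}(\dv w-5\mu)$, while the mean of $\dv w$ is $3\mu$. Thus $\dv Jw=0$ if and only if $\dv w=0$.

On harmonics of degree at least three we have $-\Delta_{\Sp^2}\ge12$. Denoting the tangential part of $w$ by $w_{\rm tan}$, we get
\[
|\ip w{\cK w}|\le5\nrm{w_{\rm tan}}_0\Big(\frac{\nrm{w_r}_0}{\sqrt{12}}+\nrm{\Pi w_r}_0\Big)\le\frac5{2\sqrt{12}}\nrm w_0^2+5\nrm w_0\nrm{\Pi w_r}_0 .
\]
Since $5/(2\sqrt{12})<3/4$, this proves \eqref{eq:Jpos}. Finally,
\[
[u\cdot\nabla,J]w=-5|x|^{-7}(x\cdot u)w+u\cdot\nabla\cK w-\cK\dv(w\otimes u),\qquad
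\ip{w\cdot\nabla\alpha}{\cK w}=-\ip\alpha{w\cdot\nabla\cK w}.
\]
Both bounds in \eqref{eq:Jcomm} follow, because $\cK$ maps $L^2$ to $H^1$ and $H^{-1}$ to $L^2$.
\end{proof}

For symmetric $w$ we have $\Pi w_r=0$. Testing with $J\PP w$ then shows that a symmetric field which is orthogonal to all symmetric test fields is a gradient.

\subsection{Proof of the propositions}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Subtracting $y$ from $\xi$ and changing $f,f_0$ accordingly, we may assume $y=0$. We then seek a divergence-free $\xi$ with $\xi(T)=0$. Write $K=K(X)$.

\smallskip\noindent(i) Weak formulation.
Let $\zeta(t)$ be a test field with $\zeta(T)=0$, and put $\varphi=F\zeta$. Integration by parts in time turns \eqref{eq:LP} into
\begin{equation}\label{eq:weak}
B(\xi,\zeta)=-\int_0^T\ip f\zeta\,dt-\ip{f_0}{\zeta(0)},
\end{equation}
where
\[
B(\xi,\zeta)=\int_0^T\big(\ip{\dot\eta}{\dot\varphi}+\ip{\ddot F\xi}\varphi\big)dt+\ip{M^T\eta+\kappa\chi\eta}\varphi\big|_{t=0}.
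\]

\smallskip\noindent(ii) Coercivity.
In case (F), set $\cJ\xi=\xi$. By \eqref{eq:K}, the choice of $\kappa$, and $\eta(T)=0$,
\[
B(\xi,\cJ\xi)\ge(1-KT^2-KT)\nrm{\dot\eta}_{L^2_tL^2}^2\ge\tfrac12\nrm{\dot\eta}_{L^2_tL^2}^2 .
\]

In case (S), let $w$, $u$, $\alpha$ be the compositions of $\eta$, $\dot X$, $\ddot X$ with $X^{-1}$, and let $D=\partial_t+u\cdot\nabla$. Since $\det F=1$, the fields $w$ and $u$ are divergence-free, and $\cJ\xi=F^{-1}(Jw)\circ X$ is a test field. By \eqref{eq:sphere},
\[
B(\xi,\cJ\xi)=\int_0^T\big(\ip{Dw}{JDw+[u\cdot\nabla,J]w}+\ip{w\cdot\nabla\alpha}{Jw}\big)dt+\ip{(\nabla u)^Tw+\kappa w}{Jw}\big|_{t=0}.
\]
We apply Lemma \ref{lem:J}, the inequality $w\cdot(w\cdot\nabla\alpha)\ge-K|w|^2$, and the choice of $\kappa$. With norms in $L^2_tL^2$ unless indicated otherwise, this gives
\[
B(\xi,\cJ\xi)\ge\tfrac14\nrm{Dw}^2-CK\nrm w\big(\nrm{Dw}+\nrm w\big)-C\nrm{\Pi(Dw)_r}^2-C\kappa\nrm{\Pi w_r(0)}_0^2 .
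\]
By \eqref{eq:K}, $|X(t,a)|$ changes by at most a factor two over $[0,T]$. Since $\nrm w_0^2=\int|\eta|^2|X|^{-5}$ and $\eta(T)=0$, we have $\nrm w\le CT\nrm{Dw}$. The second term is therefore absorbed if $c_0$ is small. The last two terms vanish for symmetric $\xi$. In general, they involve finitely many integrals of $\xi$ and $\dot\xi$ against functions whose $H^1$ norms are at most $P^C$.

In both cases we conclude that
\begin{equation}\label{eq:coercive}
B(\xi,\cJ\xi)\ge P^{-C}\nrm\xi_{H^1_tL^2}^2-P^C\nrm\xi_{1,-1}^2 .
\end{equation}
In the same way, at each fixed time and for divergence-free $z$,
\begin{equation}\label{eq:static}
\ip{F^TFz}{\cJ z}\ge P^{-C}\nrm z_0^2-P^C\nrm z_{-1}^2 .
\end{equation}
The negative terms are absent for symmetric fields. By Lemma \ref{lem:J}, $\cJ$ is an isomorphism onto the test fields, both in $L^2$ and in $H^1_tL^2$. It preserves symmetry and has norm at most $P^C$.

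\smallskip\noindent(iii) Existence.
The Lax--Milgram theorem, applied to $B(\xi,\cJ\xi')$ on symmetric fields, gives a solution $\xi\in H^1_tL^2$ of \eqref{eq:weak}. The equation shows that $\partial_t\PP(F^TF\dot\xi)\in L^2_tL^2$. By \eqref{eq:static}, the map $z\mapsto\PP(F^TFz)$ is invertible on symmetric divergence-free fields, and it is Lipschitz in time. Hence $\xi\in H^2_tL^2$, and \eqref{eq:LP} holds.

Testing the equation with $\cJ\ddot\xi$ at a fixed time bounds $\ddot\xi(t)$ in terms of $f(t)$ and $\dot\xi(t)$. We use this bound first in $L^2_t$, which controls $\dot\xi$ in $L^\infty_t$, and then in $L^\infty_t$. The result is
\begin{equation}\label{eq:base}
\nrm\xi_{2,0}\le P^C\big(\nrm f_{0,0}+\nrm{f_0}_0+\nrm\xi_{2,-1}\big),
\end{equation}
where the last term is absent for symmetric $\xi$. The derivation applies to every divergence-free solution with $\nrm\xi_{2,0}<\infty$, symmetric or not.

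\smallskip\noindent(iv) Higher derivatives.
The derivative $Z_i\xi$ need not be symmetric. However, it is divergence-free, it vanishes at $t=T$, and $\nrm{Z_i\xi}_{2,-1}\le C\nrm\xi_{2,0}$. It solves the same problem with data $Z_if-[Z_i,\cL]\xi$ and $Z_if_0-[Z_i,\cL_0]\xi$, and these commutators contain no spatial derivatives of $\xi$. Applying \eqref{eq:base} to difference quotients along the $Z_i$ shows that $\xi$ is as regular as the data. Three such steps give, for every smooth divergence-free solution,
\[
\nrm\xi_{2,3}\le P^C\big(\nrm f_{0,3}+\nrm{f_0}_3+\nrm\xi_{2,0}\big).
\]
Let $x_n=\max_{|w|=n}\nrm{Z^w\xi}_{2,3}$, and let $d_n$ be the corresponding norm of the data. A derivative of order $i\ge1$ of the coefficients is a multiplier on $H^3$ of norm at most $i!^2P^{Ci}$. Applying the last inequality to $Z^w\xi$, we find
\[
x_n\le P^C\Big(d_n+\sum_{i=1}^n\binom ni i!^2P^{Ci}x_{n-i}\Big),\qquad n\ge0 .
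\]
This implies the Sobolev bounds. Multiplying by $\rho^n/n!^2$ and summing over $n$ gives the Gevrey bound for $\rho\le P^{-C}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
In this proof $C$ does not depend on $N$ or $s$. Apply the spectral projection of $-\sum Z_i^2$ on $[0,k^4]$ to $Y-\id$ and $V$. This produces a symmetric pair $(Y^\flat,V^\flat)$ of size $k^C$. For $n\le N$,
\[
\nrm{Y^\flat-Y}_{2,n}+\nrm{V^\flat-V}_n\le C(\sqrt3/k^2)^Nk^{n+N+1}\le k^{n+1-N/2}.
\]
By Lemma \ref{lem:poly}, the residuals of the new pair have size $k^C$, and $\Res(Y^\flat,V^\flat)\le k^{C-N/2}$. By \eqref{eq:interp}, for $\rho=k^{-C}$ the Gevrey norms of the residuals and of their first spatial derivatives are at most $k^{C-N/4}$.

In case (S), we next replace $Y^\flat$ by $(\det\nabla Y^\flat)^{-1/3}Y^\flat$. This map has Jacobian exactly one, because the prefactor has degree zero. By the binomial series, it differs from $Y^\flat$ by $k^{C-N/4}$ in Gevrey norm. The bounds on the size and on the residuals therefore persist, with a larger $C$.

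For large $N$ we have $K(Y^\flat)\le K(Y)+1$, so Proposition \ref{prop:linear} applies to $Y^\flat$. With $F=\nabla Y^\flat$, we look for a solution of the form
\[
X=Y^\flat+F\xi,\qquad W=V^\flat+\kappa F^TF\xi|_{t=0}.
\]
Using $\nabla\eta^Tz\equiv-\nabla z^T\eta$ and \eqref{eq:piola}, we compute
\begin{align*}
\cE(X)&=\cE(Y^\flat)+\PP\cL\xi+\PP\big((F^T\ddot F-\ddot F^TF)\xi\big)+\cdots,\\
\cD(X)&=\cD(Y^\flat)+\cQ\dv\xi+\cQ\dv\big((\det F-1)\xi\big)+\cdots,\\
\cI(X,W)&=\cI(Y^\flat,V^\flat)+\PP\cL_0\xi+\cdots .
\end{align*}
The omitted terms are quadratic and cubic in $\xi$, with Gevrey norms controlled by Lemma \ref{lem:poly} up to a factor $k^C$. The nonzero entries of $F^T\ddot F-\ddot F^TF$ are, up to sign, those of $\curl\cE(Y^\flat)$, and $\det F-1=\dv\cD(Y^\flat)$. Both coefficients thus have Gevrey norm at most $k^{C-N/4}$.

Inverting $(\PP\cL,\cQ\dv,\PP\cL_0)$ by Proposition \ref{prop:linear}, we obtain a contraction on a ball $[\xi]_{2,\rho}\le k^{C-N/4}$ of symmetric fields, provided $N$ is large. Its fixed point gives a solution of size $k^{C_0}$, with $C_0$ independent of $N$. Moreover $\nrm{X-Y}_{2,s}\le s!^2k^{C(s+1)-N/4}$. The remaining claims follow by taking $N$ large in terms of $s$.
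\end{proof}

\section{Waves along a trajectory}\label{sec:ode}

\subsection{A few explicit computations}

Fix a solution and a label $a_*$, at which all quantities are evaluated in this section. In case (F), let $E_0$ be a unit vector, fixed once and for all. In case (S), take $|a_*|=1$ and $E_0=a_*$. Given $m_0\perp E_0$, put
\[
E=FE_0,\qquad m=F^{-T}m_0,\qquad b=\omega\times E .
\]
In case (S), $E$ is the position of the particle. The vectors $E$ and $\omega$ solve $\dot z=Mz$. Hence $m$ and $b$ both solve $\dot z=-M^Tz$, and both are orthogonal to $E$. Also
\[
m\times b=cE,\qquad\text{where } c=-\omega\cdot m\text{ is constant}.
\]
The velocity amplitude of a short wave with wave vector $m$ obeys the classical equation \cite{CC}
\begin{equation}\label{eq:kelvin}
\dot v+Mv=\pi m,\qquad v\cdot m=0 .
\end{equation}
The constraint forces $\pi=2\,m\cdot Mv/|m|^2$.

\begin{lemma}\label{lem:scalar}
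Suppose $c\ne0$. The solutions of \eqref{eq:kelvin} are the vectors $v=|E|^{-2}(\Theta E+c^{-1}\dot\Theta\,E\times m)$, where
\begin{equation}\label{eq:scalar}
\frac d{dt}(\cA\dot\Theta)=\cB\Theta,\qquad \cA=\frac{|m|^2}{|E|^2},\qquad \cB=\frac{2c\det(E,\dot E,m)}{|E|^4}.
\end{equation}
Moreover,
\begin{equation}\label{eq:sign}
|E|^2\,m\cdot Mv=\Theta\,m\cdot\dot E-c^{-1}\dot\Theta\det(E,m,\dot m).
\end{equation}
\end{lemma}

\begin{proof}
Put $n=E\times m$ and write $v=\Theta E/|E|^2+\Gamma n/|n|^2$. Equation \eqref{eq:kelvin} says that $\dot v+Mv$ is orthogonal to $E$ and $n$. The first condition reads
\[
\dot\Theta=(M-M^T)E\cdot v=b\cdot v=c\,\Gamma/|m|^2 .
\]
The second reads $\dot\Gamma=(\dot n-M^Tn)\cdot v$. Here $(\dot n-M^Tn)\cdot E=-2n\cdot\dot E=2\det(E,\dot E,m)$. Also
\[
\frac{(\dot n-M^Tn)\cdot n}{|n|^2}=\frac{E\cdot ME}{|E|^2}-\frac{m\cdot Mm}{|m|^2}-\frac{n\cdot Mn}{|n|^2}=\frac{2E\cdot\dot E}{|E|^2},
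\]
because $\tr M=0$. Thus $\frac d{dt}(\Gamma/|E|^2)=2\Theta\det(E,\dot E,m)/|E|^4$, which gives \eqref{eq:scalar}. Finally, \eqref{eq:sign} follows from $m\cdot Mv=-\dot m\cdot v$ and $\dot m\cdot E=-m\cdot\dot E$.
\end{proof}

\subsection{The model equation}

We turn to perturbations of \eqref{eq:model}. Let $q=\wp\wp''=2\tau^2(1-\tau)(1-3\tau)$. On $[0,\frac12]$, this function increases up to $\tau_m=(3-\sqrt3)/6>\frac15$, and $q'<0$ afterwards. We have
\[
q_m:=q(\tau_m)=\frac{2\sqrt3-3}{18}\in\Big(\frac1{100},\frac3{100}\Big),\qquad q(\tfrac13)=0,\qquad \int_0^{1/3}q=\frac2{405}.
\]

\begin{lemma}\label{lem:model}
There is $\delta_0>0$ with the following property. Let $0<\epsilon,d\le\delta_0$. Let $\sa,\sbb\in C^1[\epsilon,\frac12]$ depend continuously on $\mu\in[\frac1{100},\frac3{100}]$, and suppose that
\[
|\sa/\wp^2-1|\le\delta_0,\qquad\nrm{\sbb-\mu+q}_{C^1}\le\delta_0 .
\]
Let $(\sa\Theta')'=\sbb\Theta$, with $\Theta(\epsilon)=1$ and $\Theta'(\epsilon)=0$. Then:
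\begin{enumerate}
\item We have $0<\Theta(\tau')\le C\Theta(\tau)$ for $\tau'\le\tau$, and $|\Theta'|\le C\epsilon^{-2}\Theta$.
\item We have $\Theta(\tau')\le Ce^{-1/(120\epsilon)}\Theta(\tau)$ for $\tau'\le2\epsilon$ and $\tau\ge\frac15$.
\item For some $\mu$ there is $\tau_*\in[\tau_m,\frac25]$ with $\sbb(\tau_*)=0$, $\sbb'(\tau_*)\ge1/C$ and $\Theta'(\tau_*-d)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\varrho=\sa\Theta'/\Theta$ solves $\varrho'=\sbb-\varrho^2/\sa$ with $\varrho(\epsilon)=0$. Let $\tau_0=1/40$. On $[\epsilon,\tau_0]$ we have $0.008\le\sbb\le0.04$ and $0.9\le\sa/\tau^4\le1.1$. Hence $\tau^2$ is a supersolution and $(\tau^2-\epsilon^2)/20$ is a subsolution, so that
\[
(\tau^2-\epsilon^2)/20\le\varrho\le\tau^2\qquad\text{on }[\epsilon,\tau_0].
\]
Thus $\Theta$ increases on this interval, and $\Theta'/\Theta\ge1/(30\tau^2)$ for $2\epsilon\le\tau\le\tau_0$. In particular $\Theta(4\epsilon)\ge e^{1/(120\epsilon)}\Theta(2\epsilon)$.

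On $[\tau_0,\frac12]$ the equation is regular. Normalize $\Theta(\tau_0)=1$, so that the data $\varrho(\tau_0)\in[0,\tau_0^2]$ lie in a fixed compact set. For the unperturbed equation \eqref{eq:model} with such data, $y=\wp\Theta$ solves $y''=\mu y/\wp^2$ with $y(\tau_0)>0$ and $y'(\tau_0)>0$. It therefore stays positive. By compactness and continuous dependence, the perturbed solution satisfies $1/C\le\Theta\le C$ and $|\varrho|\le C$ on $[\tau_0,\frac12]$ if $\delta_0$ is small. This proves (1) and (2).

For $\mu=q_m$, the right side of \eqref{eq:model} is positive except at $\tau_m$. Hence $\varrho>0$ on $[\frac15,\frac12]$ for all the data above. By compactness, there is a fixed $\mu_1\in(\frac1{100},q_m)$ such that the same holds for $\mu=\mu_1$, also for the perturbed equation if $\delta_0$ is small.

For $\frac1{100}\le\mu\le\mu_1$ and $\delta_0$ small, $\sbb$ has exactly one zero $\tau_*(\mu)$ in $[\tau_m,\frac12]$. This zero is less than $\frac25$, depends continuously on $\mu$, and satisfies $\sbb'(\tau_*)\ge1/C$. The continuous function $\mu\mapsto\varrho(\tau_*(\mu)-d)$ is positive at $\mu_1$. At $\mu=\frac1{100}$, we use $\varrho'\le\sbb$ and the fact that $\mu-q\ge0$ between its second zero and $\frac13$. This gives
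\[
\varrho(\tau_*-d)\le\int_0^{1/3}(\mu-q)+C\delta_0=\frac1{300}-\frac2{405}+C\delta_0<0 .
\]
The intermediate value theorem yields (3).
\end{proof}

\subsection{The induction hypothesis}

The constants $C_*$ and $K_0$ in the next definition are fixed in Section \ref{sec:blowup}.

\begin{definition}\label{def:stage}
Put $L=P^{-C_*}$. A \emph{stage of size $P$} consists of a solution $(X,W)$ of size $P$ on $[0,T]$, a label $a_*$, a vector $m_0\perp E_0$, times $t_0\ge0$ and $t_*$, and a solution $\Theta$ of \eqref{eq:scalar} on $[t_0,T]$. They are required to satisfy the following conditions.
\begin{itemize}
\item[(a)] $K(X)\le K_0-2/P$, \ $(K_0+1)T\le c_0$, \ $|a_*-a_0|\le r_0-2/P$, \ $1/P\le|m_0|\le P$, \ $|c|\ge1/P$.
\item[(b)] On $[t_0,T]$ we have $m\cdot Mv\ge0$ and $|\dot\Theta|\le P\Theta$. Also $0<\Theta(t')\le P\Theta(t)\le P^2$ for $t'\le t$.
\item[(c)] We have $t_0+2/P\le t_*\le T-1/P$ and
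\[
\cB(t_*)=0,\quad\dot\cB(t_*)\ge1/P,\quad m\cdot\dot E(t_*)\ge1/P,\quad\Theta(t_*-L/3)=1,\quad\dot\Theta(t_*-L/3)=0 .
\]
\item[(d)] Either $t_0=0$, or $\Theta\le e^{-(\log P)^3}$ on $[t_0,t_0+1/P]$.
\end{itemize}
\end{definition}

Thus a stage is an exact solution together with a wave that has not yet been added to it. Condition (c) says that the amplitude of this wave is close to a cubic near $t_*$. Condition (d) says that the wave starts out negligibly small, unless it is the first one.

\section{Adding a localized wave}\label{sec:wave}

\begin{proposition}\label{prop:wave}
Let $s\ge3$, and consider a stage whose size $P$ is sufficiently large in terms of $s$. Let $0<\lambda_*\le P^{5C_*}$ and $k=e^{(\log P)^2}$. Then there is a solution $(\tilde X,\tilde W)$ on $[0,T]$, of size $k^{C_0}$, with the following properties.
\begin{enumerate}
\item $K(\tilde X)\le K(X)+1/P$.
\item If $t_0>0$, then $\nrm{\tilde X(0)-X(0)}_s+\nrm{\partial_t\tilde X(0)-\partial_tX(0)}_s\le1/P$.
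\item Let $\eta_*$ solve $\dot\eta_*=M\eta_*+v$ with $\eta_*(t_0)=0$. There are labels $a_\sigma$, continuous in $\sigma\in[\frac13,1]$ and within $k^{-1/2}$ of $a_*$, such that
\begin{equation}\label{eq:newF}
\nabla\tilde X(t,a_\sigma)=F(t,a_*)+\sigma\lambda_*\,\eta_*\otimes m_0+O(k^{-1/2})\qquad\text{in }C^2[t_0+1/P,T].
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N$ be given by Proposition \ref{prop:correct}. Put $\eps=1/k$ and $\ell=P^{-C_1}$, where $C_1$ is chosen below. In this proof, exponents $C$ may depend on $C_*$ but not on $C_1$ or $s$. Exponents $C'$ may also depend on $C_1$, on $s$, and on the number of derivatives taken. Only finitely many of them occur, and each $P^{C'}$ is at most $k^{1/10}$ when $P$ is large.

\smallskip\noindent(i) The amplitude equation near $a_*$.
On $B(a_*,\ell)$, define the phase by $S(a)=m_0\cdot(a-a_*)$ in case (F), and by $S(a)=m_0\cdot a/(a_*\cdot a)$ in case (S). Then $\nu=\nabla S$ equals $m_0$ at $a_*$. All objects defined on this ball are extended by symmetry to its images, which are disjoint and lie in $\{\chi=1\}$.

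At each label of the ball, consider the equation
\begin{equation}\label{eq:amp}
\cL\xi=f+\pi\nu,\qquad\xi\cdot\nu=0 ,
\end{equation}
with $\xi$ and $\pi$ unknown. We have $F^{-T}\cL\xi=\dot v+Mv$ for $v=F\dot\xi$. So \eqref{eq:amp} is a linear $2\times2$ system for $\dot\xi$, and it reduces to \eqref{eq:kelvin} when $a=a_*$ and $f=0$.

Any solution $\Theta_1$ of \eqref{eq:scalar} satisfies $\frac d{dt}(\Theta_1/\Theta)=\mathrm{const}/(\cA\Theta^2)$. With (a), (b) and Lemma \ref{lem:scalar}, this shows that the propagator at $a_*$ from time $t'$ to time $t\ge t'$ has norm at most $P^C\Theta(t)/\Theta(t')$. In a smooth frame of $\nu^\perp$, the coefficients at other labels of the ball differ from those at $a_*$ by $O(P^C\ell)$. By Duhamel's formula, the same propagator bound holds throughout the ball if $C_1$ is large.

Let $\theta\in\R/2\pi\mathbb Z$ be an additional variable. Call a function of $(t,a,\theta)$ \emph{dominated} if it is supported in the balls, vanishes for $t<t_0$, and each of its derivatives in $(a,\theta)$ is $O(P^{C'}\Theta(t))$. Suppose that $f$ is dominated, and solve \eqref{eq:amp} with $\xi=\dot\xi=0$ at $t_0$. Differentiating the equation and using the propagator bound and (b), we see that $\xi,\dot\xi,\ddot\xi$ and $\pi$ are dominated.

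Let $(\xi^\circ,\pi^\circ)$ solve \eqref{eq:amp} with $f=0$ and $\xi^\circ(t_0)=0$. For $\dot\xi^\circ(t_0)$ we take the projection onto $\nu^\perp$ of the fixed vector $F(t_0,a_*)^{-1}v(t_0)$, multiplied by $|a|$ in case (S). Then $F\xi^\circ=\eta_*$ at $a_*$. The functions $\xi^\circ,\dot\xi^\circ,\ddot\xi^\circ,\pi^\circ$ and their derivatives of order $n$ in $a$ are $O(P^{C_n}\Theta)$, with $C_n$ independent of $C_1$. Since $\pi^\circ(t,a_*)\ge0$ by (b),
\begin{equation}\label{eq:pi}
-P^C\ell\le\pi^\circ\le P^C .
\end{equation}

Choose a periodic function $\Phi$ of mean zero such that
\[
-\ell\le\Phi'\le2,\qquad\Phi'(\sigma\ell)=\sigma\ \ (\tfrac13\le\sigma\le1),\qquad|\Phi^{(n)}|\le C_n\ell^{-n}.
\]
For $\Phi'$ one can take a rescaled nonnegative bump in $[0,2\ell]$, minus a bump in $[1,6]$ with the same integral. Let $0\le\beta\le1$ be a cutoff at scale $\ell$ which is supported in $B(a_*,\ell)$ and equals one on $B(a_*,\ell/2)$. It has degree zero in case (S). If $t_0=0$, put $\psi=1$. Otherwise, let $0\le\psi(t)\le1$ be a cutoff at scale $1/P$ which vanishes for $t\le t_0+1/(2P)$ and equals one for $t\ge t_0+1/P$. The leading profile is
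\begin{equation}\label{eq:lead}
\Xi_0^*=\lambda_*\,\psi(t)\beta(a)\Phi(\theta)\,\xi^\circ(t,a).
\end{equation}

\smallskip\noindent(ii) The expansion.
We look for an approximate solution $Y=X+\eta$ of the form
\[
\eta=\eps\,\sH(t,a,kS(a)),\qquad \sH=F\Xi,\qquad \Xi=\sum_{n=0}^N\eps^n\Xi_n(t,a,\theta),
\]
and we write $\sH_n=F\Xi_n$. A bar denotes the mean in $\theta$, and a star denotes the remaining oscillatory part. Derivatives of profiles in $a$ are taken at fixed $\theta$, so that $\nabla\eta=\partial_\theta\sH\otimes\nu+\eps\nabla\sH$. The vector $\nu$ will always be multiplied by a term supported in the balls.

Since $X$ is a solution, $F^T\ddot F$ is symmetric, and
\[
\nabla Y^T\ddot Y\equiv\eps\big(\cL\Xi+(\partial_\theta\sH\cdot\ddot\sH)\nu+\eps\nabla\sH^T\ddot\sH\big).
\]
We want the bracket to be the gradient of $Q(t,a,kS)$, where $Q=\sum\eps^nQ_n$ and $Q_0^*=0$. At order $\eps^n$ this means
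\begin{equation}\label{eq:En}
\cL\Xi_n+\nu\sum_{i+j=n}\partial_\theta\sH_i\cdot\ddot\sH_j+\sum_{i+j=n-1}\nabla\sH_i^T\ddot\sH_j=\nabla Q_n+\partial_\theta Q_{n+1}\,\nu .
\end{equation}

Next, \eqref{eq:piola} gives $\det\nabla Y-1=\nu\cdot\partial_\theta\sY+\eps\dv\sY$, where
\[
\sY=\sum_n\eps^n\sY_n=\int_0^1\adj\big(F+r\,\partial_\theta\sH\otimes\nu+r\eps\nabla\sH\big)\sH\,dr .
\]
With $\sY_{-1}=0$, we therefore impose
\begin{equation}\label{eq:Dn}
\nu\cdot\partial_\theta\sY_n=-\dv\sY_{n-1}^*,\qquad\dv\bar\sY_n=0 .
\end{equation}
For any matrix $A$, the matrix $\adj(A+z\otimes\nu)$ is affine in $z$, and $\nu^T\adj(A+z\otimes\nu)=\nu^T\adj A$. The second fact shows that $\nu\cdot\sY_n-\nu\cdot\Xi_n$ involves only profiles of index less than $n$. The first shows that $\bar\sY_n-\bar\Xi_n$ involves only those profiles and $\Xi_n^*$.

Finally, at $t=0$ we have
\[
\nabla Y^T\dot Y\equiv\chi W+F^T\dot\eta-\dot F^T\eta+\nabla\eta^T\dot\eta .
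\]
Let $V^*$ be the sum of those terms on the right which contain the oscillatory part of $\eta$. It is supported where $\chi=1$. We set $V=W+\kappa F^T\bar\eta(0)+V^*$ and impose
\begin{equation}\label{eq:In}
\cL_0\bar\Xi_n+\sum_{i+j=n-1}\nabla\bar\sH_i^T\partial_t\bar\sH_j\big|_{t=0}\equiv0 .
\end{equation}

\smallskip\noindent(iii) Solving the hierarchy.
We claim that these equations can be solved for $0\le n\le N$, up to the cutoff error described below. The profiles $\Xi_n^*$, their first two time derivatives, and $Q_{n+1}^*$ will be dominated, and $\nrm{\bar\Xi_n}_{2,i}\le P^{C'}$ for each $i$. Note that the oscillatory part of a product of such profiles is dominated, because each of its terms contains an oscillatory factor and $\Theta\le P$. Given the profiles of lower index and $Q_n^*$, we proceed in four steps.
\begin{enumerate}
\item The first equation in \eqref{eq:Dn} determines $\nu\cdot\Xi_n^*$.
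\item The oscillatory part of \eqref{eq:En}, taken modulo $\nu$, is an equation of the form \eqref{eq:amp} for the component of $\Xi_n^*$ orthogonal to $\nu$. Its forcing is known and dominated. We solve it with zero data at $t_0$.
\item In the mean of \eqref{eq:En}, the first sum involves only oscillatory profiles, so it is now known. This mean equation, the second equation in \eqref{eq:Dn}, and \eqref{eq:In} form a problem of the type \eqref{eq:LP} for $\bar\Xi_n$, with $y=-\cQ\dv(\bar\sY_n-\bar\Xi_n)$. We solve it by Proposition \ref{prop:linear}.
\item The remaining oscillatory part of \eqref{eq:En} is parallel to $\nu$, and it determines $Q_{n+1}^*$.
\end{enumerate}
For $n=0$, we use \eqref{eq:lead} in place of the first two steps. This leaves the error $\lambda_*\beta\Phi\,[\cL,\psi]\xi^\circ$ in \eqref{eq:En}, which is $O(P^{C'}e^{-(\log P)^3})$ by (d). The claim follows by induction, and all profiles are symmetric.

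Apart from this error, every term left in the three equations carries at least the factor $\eps^{N+1}$. In the equation for the determinant, each such term is either supported in the balls or is the divergence of a mean field. Thus $\cQ$ may be applied to it in $L^2$. For large $P$ we obtain
\[
\Res(Y,V)\le P^{C'}\big(k^{-N-1}+e^{-(\log P)^3}\big)\le k^{-N},\qquad
\nrm{Y-\id}_{2,n}+\nrm V_n\le P^{C'}k^n\le k^{n+1}
\]
for $n\le2N$.

\smallskip\noindent(iv) The pressure bound and the conclusion.
Write $A=\lambda_*\beta\,\Phi'(kS)$ and $\eta^\circ=\psi F\xi^\circ$, and extend $m$ to the ball as $F^{-T}\nu$. Uniformly in $a$, and with two time derivatives,
\begin{equation}\label{eq:gradY}
Y=X+O(P^{C'}/k),\qquad\nabla Y=F+A\,\eta^\circ\otimes\nu+O(P^{C'}/k).
\end{equation}
Since $m\cdot\eta^\circ=0$, the matrix $F+A\eta^\circ\otimes\nu$ has determinant one and inverse $F^{-1}(I-A\eta^\circ\otimes m)$. Hence $Y$ is a flow, and
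\begin{align*}
(\partial_t^2\nabla Y)(\nabla Y)^{-1}&=\ddot FF^{-1}+A\,F^{-T}\cL(\psi\xi^\circ)\otimes m+O(P^{C'}/k)\\
&=\ddot FF^{-1}+A\psi\pi^\circ\,m\otimes m+O(P^{C'}/k).
\end{align*}
By \eqref{eq:pi} and $-\ell\le\Phi'\le2$, we have $A\psi\pi^\circ|m|^2\ge-P^C\ell$. We now fix $C_1$ so large that this is at least $-1/(2P)$. The other quantities in \eqref{eq:K} change by $O(P^{C'}/k)$, because $A=0$ wherever $\chi\ne1$. Thus $K(Y)\le K(X)+3/(4P)$.

Proposition \ref{prop:correct} now provides $(\tilde X,\tilde W)$, and (1) holds. If $t_0>0$, only the mean profiles are present near $t=0$. They contribute $O(P^{C'}/k)$ in $H^s$, which proves (2). For (3), take
\[
a_\sigma=a_*+\frac{\sigma\ell}{k}\,\frac{m_0}{|m_0|^2},
\]
normalized to unit length in case (S). Then $kS(a_\sigma)=\sigma\ell$, so that $A(a_\sigma)=\sigma\lambda_*$. Formula \eqref{eq:newF} follows from \eqref{eq:gradY}.
\end{proof}

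\section{Finite time singularity formation}\label{sec:blowup}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Fix $C_*$ sufficiently large. For each $s\ge3$ there is a threshold $\underline P(s)$ with the following property. Every stage of size $P\ge\underline P(s)$ gives rise to a stage of size $P^+=e^{C_0(\log P)^2}$, with $t_0^+>0$ and $T^+\le T$. Its velocity satisfies $\sup_{t\le T^+}\nrm{\nabla u^+(t)}_{L^\infty}\ge P$. If $t_0>0$, its flow satisfies the bound in Proposition \ref{prop:wave}(2).
\end{proposition}

\begin{proof}
In this proof, exponents $C$ do not depend on $C_*$. Put $t_-=t_*-L/3$ and $t=t_-+L\tau$, where $0\le\tau\le\frac12$. These times lie in $[t_0+1/P,T]$. In steps (i) and (ii), error terms are measured in $C^1$ with respect to $\tau$.

\smallskip\noindent(i) The old wave near $t_*$.
Let $\cA_*=\cA(t_*)$ and $\gamma=\dot\cB(t_*)/(6\cA_*)$. Both lie between $P^{-C}$ and $P^C$. By \eqref{eq:third} and (c),
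\[
\cA=\cA_*\big(1+O(P^CL)\big),\qquad\cB=\cA_*\gamma L\big(6\tau-2+O(P^CL)\big).
\]
Integrating \eqref{eq:scalar} twice from $t_-$, we find
\begin{equation}\label{eq:cubic}
1-\Theta=\gamma L^3\big(\wp+O(P^CL)\big).
\end{equation}

Define $\cB_b=2c\det(E,\dot E,b)/|E|^4$. Since $\cB(t_*)=0$, the vector $\dot E(t_*)$ lies in the span of $E$ and $m$. As $\det(E,m,b)=c|E|^2$, it follows that
\[
\cB_b(t_*)=\frac{2c^2\,m\cdot\dot E}{|m|^2|E|^2}\Big|_{t=t_*}\in[P^{-C},P^C].
\]
We apply Proposition \ref{prop:wave} with
\[
\lambda_*=\frac{100\,\cB_b(t_*)}{\cA_*\gamma^2L^4},
\]
which is at most $P^{5C_*}$ if $C_*$ is large. Put $\lambda=\sigma\lambda_*$ and $\Lambda=\lambda\gamma L^3$. Both $\lambda L^4$ and $\Lambda L$ lie between $P^{-C}$ and $P^C$.

\smallskip\noindent(ii) The new amplitude equation.
A tilde will denote a quantity of the solution $\tilde X$ at the label $a_\sigma$. Let $\tilde m=\tilde F^{-T}\nabla S(a_\sigma)$, where $S$ is the phase from Section \ref{sec:wave}. This vector is orthogonal to $\tilde E$. We use \eqref{eq:newF} together with $m\cdot\eta_*=0$, $m\cdot E=0$ and $(m\times v)\times E=-\Theta m$. Up to errors $O(k^{-1/3})$, we obtain
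\begin{equation}\label{eq:update}
\tilde E=E,\qquad\partial_t\tilde E=\dot E,\qquad\tilde m=m,\qquad\tilde M=M+\lambda\,v\otimes m,\qquad\tilde b=b-\lambda\Theta m .
\end{equation}
These errors are smaller than any fixed power of $L$ when $P$ is large.

The new wave vector is
\[
m^+=\tilde b+\lambda\tilde m .
\]
It is orthogonal to $\tilde E$ and has the form $\tilde F^{-T}m_0^+$ with $m_0^+$ constant, because the same is true of both summands. From $m^+\times\tilde b=\lambda\,\tilde m\times\tilde b$ and \eqref{eq:cubic}, we get
\[
c^+=\lambda c+O(k^{-1/4}),\qquad m^+=b+\Lambda\big(\wp+O(P^CL)\big)m+O(k^{-1/4}).
\]
The corresponding coefficients in \eqref{eq:scalar} are
\[
\cA^+=\Lambda^2\cA_*\big(\wp^2+O(P^CL)\big),\qquad
\cB^+=\lambda\Big(\cB_b+\Lambda\big(\wp+O(P^CL)\big)\cB\Big)+O(k^{-1/5}).
\]
In the variable $\tau$, the new equation is therefore $(\sa\Theta')'=\sbb\Theta$, where
\[
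\sa=\frac{\cA^+}{\Lambda^2\cA_*}=\wp^2+O(P^CL),\qquad
\sbb=\frac{L^2\cB^+}{\Lambda^2\cA_*}=\mu+\wp\,(6\tau-2)+O(P^CL),
\]
and
\[
\mu=\frac{\cB_b(t_*)}{\lambda\,\cA_*\gamma^2L^4}=\frac1{100\,\sigma}.
\]
Since $\wp\,(6\tau-2)=-q$, this is a perturbation of \eqref{eq:model}. As $\sigma$ runs over $[\frac13,1]$, the parameter $\mu$ runs over $[\frac1{100},\frac3{100}]$.

\smallskip\noindent(iii) Choice of the particle.
Put $L^+=(P^+)^{-C_*}$, $\epsilon=1/P$ and $d=L^+/(3L)$. If $C_*$ is large, Lemma \ref{lem:model} applies on $[\epsilon,\frac12]$. It selects a value of $\sigma$, a point $\tau_*$ and a solution $\Theta^+$, which we normalize by $\Theta^+(\tau_*-d)=1$. The new stage consists of $(\tilde X,\tilde W)$, $a_\sigma$, $m_0^+$, $\Theta^+$, and the times
\[
t_0^+=t_-+L/P,\qquad t_*^+=t_-+L\tau_*,\qquad T^+=t_-+L/2 .
\]

\smallskip\noindent(iv) Verification.
Recall that $P^+=k^{C_0}$ exceeds every fixed power of $P$ and of $1/L$ when $P$ is large. On $[t_0^+,T^+]$ we have $\wp\ge1/(2P^2)$ and $m\cdot\dot E\ge1/(2P)$. Hence, for large $C_*$,
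\[
m^+\cdot\partial_t\tilde E\ge P^{-C}L^{-1},\qquad |m^+|\le P^CL^{-1},\qquad|\dot m^+|\le P^CL^{-2},\qquad|c^+|\ge P^{-C}L^{-4}.
\]
These bounds and Proposition \ref{prop:wave} give (a).

Lemma \ref{lem:model}(1) gives $|\dot\Theta^+|\le P^CL^{-1}\Theta^+$ and the other bounds on $\Theta^+$ in (b). In \eqref{eq:sign} for the new wave, the first term on the right is at least $P^{-C}L^{-1}\Theta^+$, while the second is $O(P^C\Theta^+)$. The sum is positive for large $C_*$, so (b) holds.

Condition (c) follows from Lemma \ref{lem:model}(3), since $\dot\cB^+(t_*^+)=\Lambda^2\cA_*L^{-3}\sbb'(\tau_*)\ge1$. By Lemma \ref{lem:model}(2), we have $\Theta^+\le Ce^{-P/120}$ on $[t_0^+,t_0^++L/P]$. This gives (d), because $(\log P^+)^3=C_0^3(\log P)^6$.

Finally, $|v|\ge\Theta/|E|$. By \eqref{eq:update}, we therefore have $|\tilde M|\ge P^{-C}L^{-4}-P^C\ge P$ on $[t_0^+,T^+]$.
\end{proof}

\subsection{The first stage}

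\begin{lemma}\label{lem:first}
There is $K_0$ such that stages of size $P$ exist for all large $P$.
\end{lemma}

\begin{proof}
Take $a_*=a_0$ and a positively oriented orthonormal basis with $e_1=E_0$. We look for smooth symmetric data $u_0$, supported in $\{\chi=1\}$, such that
\[
\nabla u_0(a_0)=M^\circ-A\,e_2\otimes e_3,\qquad M^\circ=e_2\otimes e_1-e_1\otimes e_3 .
\]
For the flow with $X(0)=\id$ and for $m_0=e_2$, we then have at $t=0$
\[
\dot E=m=e_2,\qquad c=1,\qquad\cB=0,\qquad\dot\cB=2(A-e_3\cdot\ddot E),\qquad\ddot E=-\partial_1\nabla p(a_0).
\]
We want to arrange $\dot\cB(0)>0$.

Let $y=x-a_0$ in case (F) and $y=x$ in case (S). Let $u^\circ$ be the symmetric extension of $\curl(\frac13\beta_0\,(M^\circ y)\times y)$, where $\beta_0$ is a cutoff near $a_0$, of degree zero in case (S). Then $\nabla u^\circ(a_0)=M^\circ$. Let $p^\circ$ be the pressure of $u^\circ$, and put $A=1+|\partial_1\partial_3p^\circ(a_0)|$.

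Fix a bump function $\beta_1$ equal to one near zero, and let $\delta$ be small. We add to $u^\circ$ the symmetric extension of the divergence-free field
\begin{align*}
w&=-\tfrac A2\,\nabla\big(y_3^2\,\beta_1(y_1/\delta)\beta_1(y_2/\delta^2)\beta_1(y_3/\delta^2)\big)\times e_1&&\text{in case (F)},\\
w&=-\tfrac A2\,\nabla\big(x_3^2x_1^{-1}\,\beta_1(x_2/\delta x_1)\beta_1(x_3/\delta x_1)\mathbf 1_{x_1>0}\big)\times x&&\text{in case (S)}.
\end{align*}
In both cases $\nabla w(a_0)=-Ae_2\otimes e_3$. The resulting change $\phi$ in $\tr(\nabla u)^2$ is bounded uniformly in $\delta$.

In case (F), the part of $\phi$ near $a_0$ is supported in a tube of radius $O(\delta^2)$ and satisfies $\partial_1\phi=O(1/\delta)$. The kernel of $\cQ$ is $O(|y|^{-2})$, so this part changes $\partial_1\nabla p(a_0)$ by $O(\delta)$. Its images stay away from $a_0$ and have small volume, so their contribution also tends to zero. In case (S), $\partial_1\nabla p(a_0)=\nabla p(a_0)$ by homogeneity. Here $\phi\to0$ in $L^4(\Sp^2)$, so $\cQ\phi\to0$ uniformly. Thus $\dot\cB(0)>0$ for small $\delta$.

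With $W=u_0$, the flow of these data is a solution on a short time interval. Let $K_0=K(X)+2$, computed on that interval. Restrict to $[0,T]$ with $(K_0+1)T\le c_0$, and set $t_0=0$ and $t_*=T/2$. Redefine $m_0$ so that $m(t_*)$ is the projection of $\dot E(t_*)$ onto $E(t_*)^\perp$. Then $\cB(t_*)=0$. If $T$ is small, continuity gives $c>0$, $\dot\cB(t_*)>0$ and $m\cdot\dot E>0$. Moreover, the solution of \eqref{eq:scalar} with $\Theta(t_*)=1$ and $\dot\Theta(t_*)=0$ satisfies $\frac12<\Theta<2$ on $[0,T]$, and $m\cdot Mv>0$ there by \eqref{eq:sign}.

Proposition \ref{prop:correct}, applied to $(X,W)$ with $k$ large, replaces this solution by an arbitrarily close one of finite size. Choosing $m_0$ by the same rule, we keep $\cB(t_*)=0$ and all the strict inequalities. Fix this new solution. For large $P$, the inequalities also persist when the conditions on $\Theta$ are imposed at $t_*-L/3$ instead of $t_*$. All the requirements of Definition \ref{def:stage} then hold.
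\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
By Lemma \ref{lem:first}, there is a stage of some large size $P_1\ge\underline P(3)$. We apply Proposition \ref{prop:step} repeatedly. At the $j$-th step we use the largest $s=s_j\le j+2$ with $\underline P(s)\le P_j$. Then $s_j\to\infty$ and $\sum1/P_j<\infty$.

We obtain flows $X^j$ and velocities $u^j$ on intervals $[0,T_j]$ with $T_j$ nonincreasing, and
\begin{equation}\label{eq:diverge}
\sup_{t\le T_j}\nrm{\nabla u^j(t)}_{L^\infty}\to\infty .
\end{equation}
For $j\ge2$, the increments of $X^j(0)$ and $\partial_tX^j(0)$ have norm at most $1/P_j$ in $H^{s_j}$. Hence $X^j(0)-\id$ and $\partial_tX^j(0)$ converge in every $H^n$. The limit $X^\infty$ of $X^j(0)$ has Jacobian one, so it is a smooth diffeomorphism commuting with $G$. It follows that $u^j(0)=\partial_tX^j(0)\circ X^j(0)^{-1}$ converges in every $H^n$ to a symmetric divergence-free field $u_0$. In case (S), this field has degree one.

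Let $T^*$ be the lifespan of the solution with data $u_0$. If $T^*>T_1$, Lemma \ref{lem:local} would bound $\nabla u^j$ on $[0,T_1]$ uniformly for large $j$, contradicting \eqref{eq:diverge}. Hence $T^*\le T_1<\infty$, and the same lemma gives $\int_0^{T^*}\nrm\omega_{L^\infty}dt=\infty$. This proves Theorem \ref{thm:B}.

In case (F), \eqref{eq:support} shows that $\curl u_0$ is supported in the compact set $X^\infty(\operatorname{supp}\chi)$. A bijection commuting with $G$ preserves stabilizers, and the points of $\operatorname{supp}\chi$ have trivial stabilizer. This proves Theorem \ref{thm:A}.
\end{proof}

\end{document}
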